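\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{specialtheorem}{Theorem}
\renewcommand{\thespecialtheorem}{\Alph{specialtheorem}}
\newtheorem{specialcorollary}[specialtheorem]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\tF}{\widetilde F}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Decay of correlations for accessible conservative extensions\\ of pinched Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential mixing of all orders for accessible extensions of pinched transitive Anosov flows which act on the fibers by arbitrary volume-preserving diffeomorphisms of small exponential growth. The result holds for every H\"older equilibrium state of the base and every closed connected fiber. It requires neither differentiability of the strong foliations nor a doubling property.
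\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An extension of an Anosov flow need not have any hyperbolicity along its fibers. Mixing in those directions must then come from the way the strong stable and unstable foliations twist around each other. Qualitatively this is well understood: accessible, center-bunched, volume-preserving systems are mixing \cite{BW}. Much less is known about the rate.

Dolgopyat obtained exponential rates for Anosov flows with jointly non-integrable $C^1$ foliations \cite{D1} and for compact group extensions of expanding maps \cite{D2}. Siddiqi \cite{Si} combined these methods to treat locally $G$-accessible isometric extensions of Anosov flows. He assumes that the strong foliations of the base are $C^1$ and that the equilibrium state has doubling unstable conditionals, and his main examples are frame flows in quarter-pinched curvature. Since then, rapid mixing of compact group extensions has been proved under weak hypotheses \cite{PZ,CL}, and Wu \cite{Wu} has shown that ergodic frame flows in negative curvature mix exponentially for all H\"older equilibrium states.

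In all of these works the fibers move by isometries, and the problem is split along representations of a compact group. Without isometry, exponential mixing is known for certain systems with one-dimensional center \cite{CaL,TZ2}, and under hypotheses of expansion on average along the fibers, as in \cite{DD}. We show that over a pinched base, accessibility gives exponential mixing with no structure group at all.

\begin{specialtheorem}\label{A}
Let $g_t\colon N\to N$ be a smooth transitive Anosov flow, and let $f_t\colon M\to M$ be a smooth extension with closed connected fibers which preserves a fiberwise volume $\omega$. Suppose that $f_t$ is pinched (Definition \ref{pinched}) and accessible. Let $\nu$ be the equilibrium state of any H\"older potential on $N$, and let $\mu=\nu\times\omega$. Then for every $\alpha\in(0,1)$ and $k\ge1$ there are $C,c>0$ so that
\[
\left|\int\prod_{i=0}^k\varphi_i\circ f_{t_i}\,d\mu-\prod_{i=0}^k\int\varphi_i\,d\mu\right|\le Ce^{-c\min_{i\ne j}|t_i-t_j|}\prod_{i=0}^k\|\varphi_i\|_{C^\alpha}
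\]
for all $\varphi_i\in C^\alpha(M)$ and $t_i\in\R$.
\end{specialtheorem}

Pinching means that, in a suitable unit of time which may vary from point to point, the expansion and contraction rates of $g_t$ lie in $[1,\kappa]$ and the rates along the fibers lie in $[-\eps,\eps]$, where $\kappa+100\eps<2$. This is a $C^1$-open condition.

Compared with \cite[Theorem A]{Si}, the fiber need not be homogeneous, the fiber maps need not be isometries, the foliations need not be $C^1$, the measure need not be doubling, and accessibility need not be local. On the other hand, we have not been able to remove the pinching. It holds in the quarter-pinched examples of \cite{Si}, but Theorem \ref{A} does not recover the results of \cite{Si,Wu} over unpinched bases. We have not optimized the constant $100$.

Our main technical result concerns transfer operators $\LL_b$, twisted by a time frequency $b$ and by the action of the fiber maps on the whole of $L^2(F)$, where $F$ is the fiber. The operators and norms are defined in \S\ref{fourier} and \S\ref{transfer}.

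\begin{specialtheorem}\label{B}
In the setting of Theorem \ref{A}, for every sufficiently small $\beta>0$ there are $C,\delta,\Lambda>0$ so that
\[
\|\LL_b^n\psi\|_\infty\le Ce^{-\delta n}\Big(\sup_x\|\psi(x)\|_++|\psi|_\beta\Big)
\]
for all $n\ge0$, $b\in\R$ and $\psi\colon\Sigma^+\to H^1(F)$, provided that $|b|\ge\Lambda$ or that every $\psi(x)$ has mean zero.
\end{specialtheorem}

Pinching is used in two ways. First, the holonomy around a thin stable-unstable quadrilateral is described, up to a quadratic error, by a finite-dimensional space of functions. These are versions of the templates of Tsujii and Zhang \cite{Ts,TZ1}. They give a substitute for the infinitesimal transitivity group of \cite{D2,Si} which needs no transverse derivative. Second, at the scales that matter for a given frequency, these holonomies act on wave packets as translations. This reduces the problem to a scalar oscillatory integral, which we estimate by Dolgopyat's cancellation argument in the form used by Dyatlov and Jin \cite{DJ}. Our estimates are not uniform on $M$, so we count good scales along orbits and control the exceptional orbits by relative entropy. Related counting and entropy arguments appear in \cite{Wu}.

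Geodesic flows in strictly quarter-pinched curvature have $\kappa<2$, and volume-preserving Anosov flows in dimension three have $\kappa=1$. This gives the following.

\begin{specialcorollary}
Let $g_t$ be the geodesic flow of a closed manifold of strictly quarter-pinched negative curvature, or a smooth volume-preserving Anosov flow on a closed $3$-manifold. Fix an isometric extension with closed connected fiber, such as the oriented frame flow or a product $g_t\times\id_F$. Every accessible conservative extension of $g_t$ whose generator is sufficiently $C^1$-close to that of the fixed one is exponentially mixing of all orders, for every H\"older equilibrium state of $g_t$.
\end{specialcorollary}

\section{Preliminaries}

Smooth means $C^\infty$. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Dynamical preliminaries}

Let $g_t$ be a smooth transitive Anosov flow on a closed connected manifold $N$. Let $\pi\colon M\to N$ be a smooth bundle with closed connected fiber $F$, carrying a smooth family of probability volumes $\omega_z$. A \emph{conservative extension} is a smooth flow $f_t$ on $M$ with $\pi f_t=g_t\pi$ and $(f_t)_*\omega_z=\omega_{g_tz}$. We write $\nu\times\omega=\int\omega_z\,d\nu(z)$.

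\begin{definition}\label{pinched}
The extension is \emph{pinched} if there are a continuous $a\colon N\to(0,\infty)$ and constants $C,\kappa\ge1$ and $\eps\ge0$, with $\kappa+100\eps<2$, for which the following holds. For $t\ge0$, $n=\int_0^ta(g_{t'}z)\,dt'$ and unit vectors $v$ over $z$,
\begin{align*}
C^{-1}e^{n}&\le|Dg_tv|\le Ce^{\kappa n}&&\text{if }v\in E^u,\\
C^{-1}e^{-\kappa n}&\le|Dg_tv|\le Ce^{-n}&&\text{if }v\in E^s,\\
C^{-1}e^{-\eps n}&\le|Df_tv|\le Ce^{\eps n}&&\text{if $v$ is tangent to a fiber}.
\end{align*}
We call $n$ the \emph{length} of the orbit segment.
\end{definition}

Increasing $\kappa$ and $\eps$ slightly, we assume that $a$ is smooth and $\eps>0$. We put
\[
\gamma=1-12\eps.
\]
The flow $f_t$ is partially hyperbolic, and its center $E^c$ is spanned by the fibers and the flow direction. Its strong leaves $W^s,W^u$ are uniformly smooth and project diffeomorphically to those of $g_t$. We measure leaf balls $W^s_R,W^u_R$ in an adapted metric on $N$. The flow is \emph{accessible} if any two points of $M$ are joined by a path made of finitely many arcs in strong leaves. From now on $f_t$ is pinched and accessible. We write $M_*\subset M$ and $N_*\subset N$ for the sets of points whose forward and backward orbits are both dense.

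We treat time as an additional fiber coordinate. Let $\tF_z=\pi^{-1}(z)\times\R$, where $(p,\theta)$ stands for $f_\theta p$, and identify its tangent space at $(p,\theta)$ with $E^c_p$. An arc from $z$ to $z'$ in a weak stable leaf gives a \emph{holonomy} $H^s\colon\tF_z\to\tF_{z'}$, by sliding along $W^s$. We define $H^u$ likewise. Along an orbit, both are $(p,\theta)\mapsto(f_tp,\theta-t)$. If $p,q$ lie on one strong leaf, $dH_{pq}\colon E^c_p\to E^c_q$ denotes the derivative of the holonomy.

Each holonomy is the product of a volume-preserving map of fibers and a translation of $\R$, and depends continuously on the arc. In local trivializations, and for arcs of bounded length,
\begin{equation}\label{holreg}
\|H-\id\|_{C^1}\le C\cdot(\text{length of the arc}),\qquad \|H\|_{C^{k_0}}\le C,\qquad k_0=\lfloor1/(3\eps)\rfloor.
\end{equation}
This is standard (compare \cite{PSW}). Indeed, $H^s$ is the limit of the maps obtained by flowing forward, passing to the neighbouring fiber and flowing back. The fiber derivatives of $f_{\pm t}$ of order at most $j$ are $O(e^{j\eps n})$. So successive approximations differ in $C^j$ by $O(e^{-n+(2j+1)\eps n})$ times the length of the arc, which is summable for $j\le k_0+1$.

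Let $\Gamma_z$ be the group of holonomies along closed paths at $z$ made of weak stable and weak unstable arcs. By accessibility, $\Gamma_z$ acts transitively on $\tF_z$.

Fix $r>0$ much smaller than the scale of the local product structure. Points $s\in W^s_r(z)$ and $u\in W^u_r(z)$ span a \emph{quadrilateral}, whose fourth corner is defined up to the flow. Let $\Theta_z(s,u)\in\Gamma_z$ be the holonomy around it, starting towards $s$. The quadrilateral has \emph{depth} at least $n$ if $g_{t_-}s\in W^s_r(g_{t_-}z)$ and $g_{t_+}u\in W^u_r(g_{t_+}z)$ for some $t_-\le0\le t_+$ bounding an orbit segment of length at least $n$. For a map $\Theta$ close to the identity, let $\Delta(\Theta)$ be the vector field $y\mapsto\exp_y^{-1}\Theta y$. We write $\Delta_p(s,u)\in E^c_p$ for the value of $\Delta(\Theta_{\pi p}(s,u))$ at $(p,0)$.

\subsection{Symbolic dynamics}

A Markov family gives a transitive subshift of finite type $(\Sigma,\sigma)$ and H\"older maps $\chi\colon\Sigma\to N$ and $\tau\colon\Sigma\to(0,\infty)$ with $g_{\tau(x)}\chi x=\chi\sigma x$. The measure $\nu$ is the suspension of a Gibbs measure $m$ \cite{Bo,BR}. The conditional probability of $x_0$ given $(x_i)_{i>0}$ is a positive H\"older function $G$ on the one-sided shift $\Sigma^+$, and the same holds with time reversed.

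We may assume that every step has length in $[h,(1+\eps)h]$ for some $h>0$. To arrange this, pass to a higher block presentation in which the length of a step is nearly constant on each symbol, and then cut each step into a large number, depending on the symbol, of pieces of equal length. We do not need $\sigma$ to be mixing. We take the Markov family so small that two sequences which agree on $[i,j]\ni0$ are opposite corners of a quadrilateral of depth at least $h(j-i)$.

Call $x$ \emph{$r_0$-interior} if, up to a short displacement along the flow, every point of $W^u_{r_0}(\chi x)$ is coded by a sequence agreeing with $x$ on $(-\infty,0]$, and every point of $W^s_{r_0}(\chi x)$ by one agreeing with $x$ on $[0,\infty)$. Orbits in $N_*$ avoid the boundaries of the Markov rectangles. So they have unique codes, and if $\chi x\in N_*$ then all sequences near $x$ are $r_0$-interior for some $r_0>0$.

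For each symbol fix a reference sequence with that zeroth symbol, and identify the fiber over it with $(F,\omega)$ by Moser's theorem. Let $x^*$ have the reference past and the future of $x$. We identify $F\times\R$ with $\tF_{\chi x}$ by $H^u$ from the reference sequence to $x^*$, followed by $H^s$ to $x$. Local stable holonomies then become the identity, and the holonomy along one step of the flow is
\[
T(x,y,\theta)=(\sigma x,T_xy,\theta-\tau^+(x)).
\]
Here $T_x$ and $\tau^+$ depend only on $(x_i)_{i\ge0}$, and $\tau^+$ is H\"older and cohomologous to $\tau$. The natural map $\Xi\colon\Sigma\times F\times\R\to M$ is $T$-invariant, H\"older in $x$ and $C^1$ in $y$, and it turns translation in $\theta$ into $f_t$.

We also let $T$ act on $\Omega=\Sigma\times F$, where it preserves $\hat m=m\times\omega$. A point $(x,y)\in\Omega$ determines a point of $M$ over $\chi x$. Let $\Omega_*$ be the preimage of $M_*$. Let $\mathcal F_i$ be the $\sigma$-algebra of Borel sets invariant under the stable holonomies between sequences agreeing on $[i,\infty)$. Define $\mathcal P_i$ likewise with unstable holonomies and $(-\infty,i]$. Since holonomies preserve volume, the $\hat m$-conditional laws of $x_1$ given $\mathcal P_0$ and of $x_{-1}$ given $\mathcal F_0$ are given by the Gibbs weights. An \emph{$su$-state} is a $T$-invariant probability on $\Omega$ with these two conditional laws. The $su$-states form a compact set.

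\begin{lemma}\label{loops}
If $\chi x\in N_*$, every element of $\Gamma_{\chi x}$ is a uniform limit of compositions, starting and ending over $x$, of $T^{\pm1}$ and of holonomies between sequences with the same past or the same future.
\end{lemma}

\begin{proof}
By the local product structure, $N_*$ is dense in each weak leaf through a point of $N_*$. So we can move the corners of a closed path into $N_*$ one after another. We close the new path by two short arcs, whose common corner again lies in $N_*$. A stable arc between points of $N_*$ eventually flows into the interior of one Markov rectangle, and there its endpoints have codes with the same future. Unstable arcs are treated in backward time.
\end{proof}

\begin{lemma}\label{sustate}
Every $su$-state gives full measure to $\Omega_*$. In particular, $M_*$ is a dense $G_\delta$.
\end{lemma}

\begin{proof}
Let $\rho$ be an $su$-state, and let $Z\subsetneq\Omega$ be the closed invariant set of points whose orbit in $M$ misses a given nonempty open set. By Poincar\'e recurrence it suffices to show that $\rho(Z)=0$. Again by recurrence, $Z$ agrees modulo $\rho$ with the set of points whose forward orbit converges to $Z$, which lies in $\mathcal F_0$. In the same way it agrees with a set in $\mathcal P_0$. So if $\rho(Z)>0$, the normalized restriction of $\rho$ to $Z$ is an $su$-state. Its support is invariant under $T$ and, because the Gibbs weights are positive, under local holonomies. This support projects onto $\Sigma$. By Lemma \ref{loops} and accessibility it is all of $\Omega$, a contradiction.
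\end{proof}

The next large deviation bound allows arbitrary $L^2$ weights at the two ends of an orbit segment.

\begin{lemma}\label{LD}
Let $\mathcal O\supset\Omega_*$ be open and let $\eta>0$. There are a compact $Y\subset\mathcal O$ and $C,c>0$ with the following property. If $B_n$ is the set of points for which at least $\eta n$ of the iterates $T^0,\dots,T^n$ lie outside $Y$, then
\[
\int_{B_n}|\varphi\varphi'|\,d\hat m\le Ce^{-cn}\|\varphi\|_{L^2}\|\varphi'\|_{L^2}
\]
for all $\mathcal P_0$-measurable $\varphi$ and $\mathcal F_n$-measurable $\varphi'$.
\end{lemma}

\begin{proof}
By Lemma \ref{sustate} and compactness, we can choose $Y$ so that every $su$-state gives its interior measure greater than $1-\eta$. If the claim fails, then along a sequence $n\to\infty$ there are bounded $\varphi,\varphi'\ge0$ of norm one for which the integral is $Z_n=e^{-o(n)}$. Put $\rho_n=Z_n^{-1}1_{B_n}\varphi\varphi'\hat m$. Let $\mathcal H$ be the relative entropy of $\rho_n$ with respect to $\hat m$, and $\mathcal H(\mathcal A)$ that of their restrictions to a $\sigma$-algebra $\mathcal A$. Jensen's inequality gives $\mathcal H(\mathcal P_0)\ge\int\log\varphi^2\,d\rho_n$ and $\mathcal H(\mathcal F_n)\ge\int\log\varphi'^2\,d\rho_n$. Hence
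\[
\big(\mathcal H-\mathcal H(\mathcal P_0)\big)+\big(\mathcal H-\mathcal H(\mathcal F_n)\big)\le-2\log Z_n=o(n).
\]
So the nonnegative increments $\mathcal H(\mathcal P_{i+1})-\mathcal H(\mathcal P_i)$ and $\mathcal H(\mathcal F_{i-1})-\mathcal H(\mathcal F_i)$ tend to zero on average over $0\le i<n$. They are the mean relative entropies of the conditional laws of $x_{i+1}$ given $\mathcal P_i$ and of $x_{i-1}$ given $\mathcal F_i$. By Pinsker's inequality, any limit of $\frac1n\sum_{i<n}T^i_*\rho_n$ is an $su$-state. But such a limit gives the interior of $Y$ measure at most $1-\eta$.
\end{proof}

\subsection{Harmonic analysis on the fiber}\label{fourier}

Given $b\in\R$, we regard $\varphi\in L^2(F)$ as the function $e^{ib\theta}\varphi(y)$ on $F\times\R$, so that holonomies act unitarily by composition. We write $\|\varphi\|$ for the $L^2(F)$ norm and $L^2_0(F)$ for the functions of mean zero. Fix a metric on $F$ with volume $\omega$, and put
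\[
\mathcal D_b=(1+b^2+\nabla^*\nabla)^{1/2},\qquad\|\varphi\|_\pm=\|\mathcal D_b^{\pm1}\varphi\|.
\]
For $\lambda\in\{1,2,4,\dots\}$, let $\Pi_\lambda$ be the spectral projection of $\mathcal D_b$ to $[\lambda,2\lambda)$. Suppose that $\Theta$ is the product of a volume-preserving diffeomorphism and a translation, and that $\Theta^{\pm1}$ are $L$-Lipschitz. Then
\begin{equation}\label{sob}
\|\varphi\circ\Theta\|_\pm\le CL\|\varphi\|_\pm,\qquad\|\varphi\circ\Theta-\varphi\|\le C\|\Theta-\id\|_{C^1}\|\varphi\|_+.
\end{equation}

\section{Twisted transfer operators}\label{transfer}

In this section we deduce Theorems \ref{A} and \ref{B} from three results proved later: Proposition \ref{templates}(c), Lemma \ref{noeigen}, and Proposition \ref{key} below. For $\psi\colon\Sigma^+\to L^2(F)$, define
\[
(\LL_b\psi)(x)=\sum_{\sigma x'=x}G(x')e^{ib\tau^+(x')}\,\psi(x')\circ T_{x'}^{-1}.
\]
This is the conditional expectation of $\psi\circ T^{-1}$ given the future. It preserves the functions with values in $L^2_0(F)$ and does not increase $\|\psi\|_\infty=\sup_x\|\psi(x)\|$.

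Let $d(x,x')=e^{-\gamma hk}$, where $k$ is the number of initial symbols shared by $x$ and $x'$. Fix $\beta\in(0,1/2)$ so small that $G$, $\tau^+$ and $\Xi$ are $2\beta$-H\"older in the future coordinates. Let $|\psi|_\beta$ be the $\beta$-H\"older seminorm of $\psi$ as a map to $L^2(F)$, and put
\[
\|\psi\|_\lambda=\|\psi\|_\infty+\lambda^{-\beta}|\psi|_\beta.
\]
Let $\mathcal B_\lambda$ be the space of $\beta$-H\"older $\psi$ with values in the range of $\Pi_\lambda$. The following is proved in \S\ref{spectral}.

\begin{proposition}\label{key}
There are $C,c>0$, and for each $\lambda$ an integer $n_\lambda\le C\log(2\lambda)$, so that
\[
\|\LL_b^{n_\lambda}\psi\|_{L^2(\hat m)}\le C\lambda^{-c}\|\psi\|_\lambda
\]
for all $b\in\R$ and $\psi\in\mathcal B_\lambda$.
\end{proposition}

In contrast to the isometric case, $\mathcal B_\lambda$ is not invariant, so this bound cannot simply be iterated.

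\begin{lemma}\label{LY}
Uniformly in $b$, $\lambda$ and $n$,
\[
\|\Pi_\lambda\LL_b^n\psi\|_\lambda\le C\|\Pi_\lambda\LL_b^n\psi\|_\infty^{1/2}\|\psi\|_\infty^{1/2}+Ce^{-cn}\lambda^{-\beta}|\psi|_\beta.
\]
\end{lemma}

\begin{proof}
Suppose that $x_0=x_0'$, write $d=d(x,x')$, and pair the preimages $wx$ and $wx'$, where $w$ is a word of length $n$. The maps of $F\times\R$ induced by $T^n$ over $wx$ and $wx'$ differ by the unstable holonomy between two sequences with futures $x$ and $x'$; to see this, extend $w$ by its reference past. In our coordinates this holonomy is that of a quadrilateral, so by Proposition \ref{templates}(c) it is $Cd$-close to the identity in $C^1$.

By the dual of \eqref{sob}, this change of map contributes at most $C\min(1,\lambda d)\|\psi\|_\infty$ to the difference between the values of $\Pi_\lambda\LL_b^n\psi$ at $x$ and $x'$. The change of weights contributes $Cd^{2\beta}\|\psi\|_\infty$, and the change of $\psi$ contributes $e^{-cn}d^\beta|\psi|_\beta$. The difference is therefore at most
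\[
\min\big(2\|\Pi_\lambda\LL_b^n\psi\|_\infty,\ C(\lambda d)^{2\beta}\|\psi\|_\infty\big)+e^{-cn}d^\beta|\psi|_\beta.
\]
This also holds, trivially, if $x_0\ne x_0'$. Now bound the minimum by the geometric mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
\emph{High frequencies.} Let $\psi\in\mathcal B_\lambda$ with $\|\psi\|_\lambda=1$, and put $\psi_1=\LL_b^{n_\lambda}\psi$. The preceding calculation and \eqref{sob} give $|\psi_1|_\beta\le C\lambda^C$. The norm $\|\LL_b^k\psi_1(x)\|$ is bounded by the $k$th power of the scalar Ruelle operator applied to $\|\psi_1(\cdot)\|$. By the Ruelle--Perron--Frobenius theorem it is at most $C\|\psi_1\|_{L^2(\hat m)}+Ce^{-ck}\lambda^C$. So for $n=\lceil K\log(2\lambda)\rceil$ with $K$ large, we have $\|\LL_b^n\psi\|_\infty\le C\lambda^{-c}$. By \eqref{sob} we also have $\|\LL_b^n\psi(x)\|_+\le C\lambda^{K'}$ for some $K'$. Lemma \ref{LY} gives
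\[
\|\Pi_{\lambda'}\LL_b^n\psi\|_{\lambda'}\le C\min(\lambda^{-c},\lambda^{K'}/\lambda')^{1/2}+C\lambda^{-c}\lambda'^{-\beta}.
\]
Put $\tn\psi=\sum_\lambda\lambda^{2\alpha_0}\|\Pi_\lambda\psi\|_\lambda$. For small $\alpha_0\in(0,\beta/2)$, summation over $\lambda'$ gives $\tn{\LL_b^n\psi}\le C\lambda^{-2\alpha_0}$.

Fix $b$, a horizon $k_1$ and $\delta\le\alpha_0/K$, and put $\mathsf w(\psi)=\max_{k\le k_1}e^{\delta k}\|\LL_b^k\psi\|_\infty$. Let $\mathsf A<\infty$ be the least constant with $\mathsf w(\psi)\le\mathsf A\tn\psi$ for all $\psi$, or for all $\psi$ with values in $L^2_0(F)$ if $|b|<\Lambda$. The dyadic number $\Lambda$ is chosen below. Since $\tn\psi\le C(\sup\|\psi(x)\|_++|\psi|_\beta)$, it suffices to bound $\mathsf A$ independently of $b$ and $k_1$. From $\mathsf w(\psi)\le e^{\delta n}(\|\psi\|_\infty+\mathsf w(\LL_b^n\psi))$ we obtain
\begin{equation}\label{high}
\mathsf w(\psi)\le C(\lambda^{\alpha_0}+\mathsf A\lambda^{-\alpha_0})\|\psi\|_\lambda\qquad(\psi\in\mathcal B_\lambda).
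\end{equation}

\emph{Low frequencies.} The spaces $\mathcal B_\lambda$ with $\lambda<\Lambda$ vanish unless $|b|<\Lambda$. Let $\Pi$ be the spectral projection of $\nabla^*\nabla$ to $[0,\Lambda^2]$. The functions $\psi$ with values in $\Pi L^2_0(F)$ and $\|\psi\|_\Lambda\le1$ form a compact set in the uniform norm, and the functions $\Pi\LL_b^k\psi$ are equicontinuous by Lemma \ref{LY}. By Lemma \ref{noeigen}, $\LL_b^k$ tends weakly to zero on $L^2(\Sigma^+,L^2_0(F))$ along a sequence of $k$. Along this sequence $\|\Pi\LL_b^k\psi\|_\infty\to0$, uniformly on our compact set.

Now let $\lambda<\Lambda$, let $\psi\in\mathcal B_\lambda$ have mean zero and $\|\psi\|_\lambda=1$, and put $\psi_{\lambda'}=\Pi_{\lambda'}\LL_b^k\psi$. By Lemma \ref{LY} and \eqref{sob}, we can choose $k$, independently of $\psi$, so that
\[
\sum_{\lambda'<\Lambda}\tn{\psi_{\lambda'}}\le\tfrac18,\qquad\|\psi_{\lambda'}\|_{\lambda'}\le\min(C,C_{k,\Lambda}\lambda'^{-\beta})\quad\text{for all }\lambda',
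\]
where $C$ is independent of $k$ and $\Lambda$. Since $\LL_b$ is continuous in $b$, finitely many values of $k$ serve for all $|b|\le\Lambda$. If $\Lambda$ was chosen large enough, \eqref{high} gives $\sum_{\lambda'\ge\Lambda}\mathsf w(\psi_{\lambda'})\le C_\Lambda+\mathsf A/8$. Taking $\delta$ so small that $e^{\delta k}\le2$, we get $\mathsf w(\psi)\le C_\Lambda+\mathsf A/2$.

Together with \eqref{high} for $\lambda\ge\Lambda$, this shows that $\mathsf A\le C_\Lambda+\mathsf A/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For continuous $\Psi$, let $\|\Psi\|_s$ be the sum of its supremum norm and its $\alpha$-H\"older seminorm along local strong stable leaves. It suffices to prove that
\begin{equation}\label{twopoint}
\left|\int\varphi\cdot\Psi\circ f_{2t}\,d\mu-\int\varphi\,d\mu\int\Psi\,d\mu\right|\le Ce^{-ct}\|\varphi\|_{C^4}\|\Psi\|_s.
\end{equation}
Indeed, mollification replaces $C^4$ by $C^\alpha$ at the cost of decreasing $c$. If $t_0\le\dots\le t_k$, we then take $\Psi=\prod_{i\ge1}\varphi_i\circ f_{t_i-t_1}$, for which $\|\Psi\|_s\le C\prod_{i\ge1}\|\varphi_i\|_{C^\alpha}$, and use induction on $k$.

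Normalize both norms in \eqref{twopoint} to be one. Let $\vartheta_0$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\vartheta(x,\theta)=\vartheta_0(\theta)-\vartheta_0(\theta-\tau^+(x))$. Then $\sum_{n\in\mathbb Z}\vartheta\circ T^n=1$, so $\Xi$ maps $\vartheta\,d\hat m\,d\theta$ to $\bar\tau\mu$, where $\bar\tau=\int\tau\,dm$. Let $A$ be the conditional expectation of $\vartheta\cdot\varphi\circ\Xi$ given $((x_i)_{i\ge0},y,\theta)$, and let $B=\vartheta\cdot\Psi(f_t\Xi(x^*,y,\theta))$. Replacing $x$ by $x^*$ here costs $O(e^{-ct})$. So for large $t$ the first integral in \eqref{twopoint} is $\bar\tau^{-1}\mathsf c(t)+O(e^{-ct})$, where
\[
\mathsf c(t')=\sum_{n\ge0}\int A(x,y,\theta)\,B(T^n(x,y,\theta+t'))\,d\hat m\,d\theta.
\]
With $A_b=\int Ae^{-ib\theta}d\theta$ and $B_b=\int Be^{ib\theta}d\theta$, we have for $\operatorname{Im}b>0$
\[
\int_\R e^{ibt'}\mathsf c(t')\,dt'=\sum_{n\ge0}\int\LL_b^nA_b\cdot B_b\,d\hat m.
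\]
For $|\operatorname{Im}b|\le1$ the function $B_b$ is bounded. By integration by parts, the norm of $A_b$ appearing in Theorem \ref{B} is $O((1+|b|)^{-2})$.

For fixed $\psi$, the function $b\mapsto\LL_b^n\psi$ is entire and bounded by $e^{Cn}\|\psi\|_\infty$ on this strip. The two-constants theorem therefore extends Theorem \ref{B}, with $\delta/2$ and $\Lambda+1$ in place of $\delta$ and $\Lambda$, to a strip $|\operatorname{Im}b|\le\delta'$. It remains to consider the fiber average of $A_b$ for $|\operatorname{Re}b|\le\Lambda+1$. On it $\LL_b$ is the usual twisted Ruelle operator of $g_t$. This flow is accessible, so it is not a constant-time suspension and is weakly mixing. Hence $(1-\LL_b)^{-1}$ is holomorphic on H\"older functions near the real axis, apart from a simple pole at $0$ \cite[Chapters 4--6]{PP}. Shifting the contour gives $\mathsf c(t)=\bar\tau^{-1}\int A\int B+O(e^{-ct})$, and \eqref{twopoint} follows.
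\end{proof}

\section{Local non-integrability from accessibility}

In this section $n$ denotes the length of the orbit segment under discussion, usually the one from $p$ to $f_tp$.

\subsection{Templates}

\begin{proposition}\label{templates}
There are a finite-dimensional vector bundle $\mathcal E$ over $M$, an invertible linear cocycle $A_t$ on $\mathcal E$, linear maps $\mathcal T_p\colon\mathcal E_p\to C(W^u(p),E^c_p)$, and vectors $\mathsf e(p,s)\in\mathcal E_p$ for $s\in W^s_r(\pi p)$. They are all continuous, $\mathcal T_p$ in the sense of uniform convergence on leaf balls, and they have the following properties for $t\ge0$.
\begin{itemize}
\item[(a)] We have $\|A_t^{-1}\|\le Ce^{(\kappa+2\eps)n}$ and
\[
(\mathcal T_{f_tp}A_t\mathsf e)\circ f_t=Df_t\,\mathcal T_p\mathsf e,\qquad\mathsf e(f_tp,g_ts)=A_t\mathsf e(p,s).
\]
On $W^u_r(p)$, the function $\mathcal T_p\mathsf e$ has H\"older norm at most $C|\mathsf e|$, for a fixed exponent.
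\item[(b)] For $q\in W^u_r(f_tp)$,
\[
\Delta_{f_tp}(g_ts,\pi q)=\big(\mathcal T_{f_tp}A_t\mathsf e(p,s)\big)(q)+O(e^{-2\gamma n}).
\]
\item[(c)] The holonomy around a quadrilateral of depth at least $n$ satisfies $\|\Theta-\id\|_{C^3}\le Ce^{-\gamma n}$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The linearized problem.} The bundle $\mathcal N=TM/E^u$ is uniformly smooth along unstable leaves. Let $|v|$ be the $C^2$ norm of a section of $\mathcal N$ over $W^u_{2r}(p)$, and put $f_{t*}v=(Df_t\,v)\circ f_{-t}$. On $W^u_{2r}(f_tp)$, the first two derivatives of $f_{-t}$ are $O(e^{-n})$. By the Leibniz rule, $(Df_t|_{\mathcal N})\circ f_{-t}$ has $C^2$ norm $O(e^{\eps n})$ there. Hence
\begin{equation}\label{vanish}
|f_{t*}v|\le Ce^{-(j-\eps)n}|v|\qquad\text{if the $(j-1)$-jet of $v$ vanishes at $p$},\quad j=1,2.
\end{equation}
Let $\mathcal K_p$ consist of the sections with $v(p)=0$ and $Dv(p)\in\Hom(E^u,E^s)$. This family is invariant. On it the derivative at the base point decays like $e^{-2n}$. Splitting off this derivative after each unit of length and summing \eqref{vanish} with $j=2$, we get $|f_{t*}v|\le Ce^{-(2-\eps)n}|v|$ on $\mathcal K_p$.

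Let $\mathcal E_p$ be the quotient of the $C^2$ sections by $\mathcal K_p$, and let $A_t$ be the induced cocycle. It has the invariant subbundle $\Hom(E^u,E^c)$ with quotient $\mathcal N$, which gives the bound on $A_t^{-1}$. Choose linear right inverses $\iota_p$ of the quotient maps, continuous in $p$, and put
\[
\mathcal J_p\mathsf e=\lim_{t\to\infty}f_{t*}\,\iota_{f_{-t}p}A_{-t}\mathsf e.
\]
Terms one unit of length apart differ by the image of an element of $\mathcal K$ of size $O(e^{(\kappa+2\eps)n})$, hence by $O(e^{(\kappa+3\eps-2)n})$. So the limit exists in $C^2$ on every leaf ball, uniformly in $p$. It has class $\mathsf e$ and satisfies $f_{t*}\mathcal J_p=\mathcal J_{f_tp}A_t$. With $\mathrm{pr}^c$ the projection to $E^c$ along $E^s\oplus E^u$, define
\[
(\mathcal T_p\mathsf e)(q)=dH_{qp}\,\mathrm{pr}^c(\mathcal J_p\mathsf e)(q).
\]
This is equivariant, and it is H\"older in $q$ because the invariant splitting is.

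\emph{Neighbouring leaves.} Let $p'\in W^s(p)$ lie over $s$. Represent $\mathcal N$ by a smooth complement of $E^u$. For large $t$, the leaf $W^u(f_tp')$ is the graph of a section $v_n$ over $W^u_{2r}(f_tp)$. These sections tend to zero uniformly and are bounded in every $C^j$ norm, and $|v_n(f_tp)|\le Ce^{-n}$. Over a fixed length $l$, the graph transform differs from $f_*$ by $O_l(|v_n|^2)$ in $C^0$. By interpolation it differs by $O_l(|v_n|^{2-\eps})$ in $C^2$. So \eqref{vanish} with $j=1$ gives
\[
|v_{n+l}|\le Ce^{-(1-\eps)l}|v_n|+C_le^{-n}+C_l|v_n|^{2-\eps}.
\]
Taking $l$ large, we get $|v_n|\le Ce^{-(1-2\eps)n}$. It follows that $v_{n+1}=f_*v_n+O(e^{-(2-5\eps)n})$.

Since $\kappa+2\eps<2-5\eps$, the classes $A_t^{-1}[v_n]$ converge uniformly to a vector $\mathsf e(p,s)$, and $[v_n]-A_t\mathsf e(p,s)=O(e^{-(2-5\eps)n})$. The remainders $v_n-\mathcal J[v_n]$ lie in $\mathcal K$ and obey the same recursion, so they satisfy the same bound. Thus
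\begin{equation}\label{jacobi}
v_n=\mathcal J_{f_tp}A_t\mathsf e(p,s)+O(e^{-(2-5\eps)n}).
\end{equation}
The limit $\mathsf e(p,s)$ is equivariant by construction, so (a) holds.

\emph{The quadrilateral.} The first two sides of the quadrilateral in (b) take $f_tp$ to a point $p''$ on the graph of $v_n$. The third takes $p''$ to a point $q'$ on the center leaf of $q$. By transversality, both points are within $C|v_n|$ of $q$. Work in a chart at $q$, up to errors $O(|v_n|^2)$. Then $p''-q\equiv v_n(q)$ modulo $E^u_q$. Applying \eqref{holreg} to the third side, we also have $p''-q'\in E^s_q$. So $q'-q=\mathrm{pr}^cv_n(q)$. The fourth side is bounded in $C^2$ and takes $q$ to $f_tp$. Therefore
\[
\Delta_{f_tp}(g_ts,\pi q)=dH_{q,f_tp}\,\mathrm{pr}^cv_n(q)+O(|v_n|^2),
\]
and \eqref{jacobi} gives (b).

This formula also shows that, at the end of an orbit segment realizing the depth, the holonomy is $Ce^{-(1-2\eps)n}$-close to the identity in $C^0$. At any other time of the segment it is then $Ce^{-(1-3\eps)n}$-close. Interpolation with \eqref{holreg} gives (c), because $(1-3\eps)(1-3/k_0)\ge\gamma$.
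\end{proof}

\subsection{Infinitesimal holonomies}

We cannot differentiate $\Theta_z(s,u)$ in $s$, but it is H\"older of exponent $\gamma/\kappa>1/2$. This is enough to produce vector fields, by the usual proof of the sewing lemma \cite{FP}.

\begin{lemma}\label{sewing}
Let $\Theta_t$, $t\in[0,1]$, be a path in $\Gamma_z$ with $\Theta_0=\id$ and $\|\Theta_{t'}\Theta_t^{-1}-\id\|_{C^3}\le\delta|t-t'|^{\gamma/\kappa}$, where $\delta$ is small. To each dyadic interval $[t,t']$ we can associate a $C^2$ vector field $X_{t,t'}$ so that
\begin{equation}\label{sew}
\|X_{t,t'}-\Delta(\Theta_{t'}\Theta_t^{-1})\|_{C^2}\le C\delta^2|t-t'|^{2\gamma/\kappa}.
\end{equation}
It is the limit of the sums $\sum_i\Delta(\Theta_{t_{i+1}}\Theta_{t_i}^{-1})$ over the dyadic subdivisions of $[t,t']$. It preserves every $C^2$ subbundle, and annihilates every locally integrable function, which is invariant under all the $\Theta_t$.
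\end{lemma}

\begin{proof}
In $C^2$ we have $\Delta(\Theta\Theta')=\Delta(\Theta)+\Delta(\Theta')+O(\|\Theta-\id\|_{C^3}\|\Theta'-\id\|_{C^3})$. Since $2\gamma/\kappa>1$, the sums converge geometrically and \eqref{sew} holds.

Write $\Theta$ for one increment and $\Delta=\Delta(\Theta)$. Let $V$ be a local section of an invariant subbundle, and $\xi$ a form annihilating the subbundle. Expanding $\xi(D\Theta\,V)=0$ gives $\xi([\Delta,V])=O(\|\Delta\|_{C^2}^2)$. Summing and passing to the limit gives $\xi([X,V])=0$.

If $\varphi$ is invariant and $\zeta$ is a test function, then $\int\varphi\,(\zeta\circ\Theta-\zeta)=0$. In the same way we get $\int\varphi\,X\zeta=0$. The case $\varphi=1$ shows that $X$ is divergence free, so $X\varphi=0$ as a distribution.
\end{proof}

The lemma applies to $\Theta_t=\Theta_z(s(t),u)$, where $s(t)$ is the geodesic from $z$ to $s$ in $W^s(z)$ and the quadrilateral is small. Indeed, each increment is conjugate, by a bounded holonomy, to the holonomy around a quadrilateral at $s(t)$ with stable side from $s(t)$ to $s(t')$. A quadrilateral whose stable side has size $\varrho$ has depth at least $\kappa^{-1}\log(1/\varrho)-C$, so Proposition \ref{templates}(c) gives the required bound. The next lemma is in the spirit of the Ambrose--Singer theorem.

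\begin{lemma}\label{AS}
Let $D\subset E^c$ be a continuous subbundle, invariant under the flow and the holonomies. If $\Delta_p(s,u)\in D_p+O(d(\pi p,s)^{2\gamma/\kappa})$ for all quadrilaterals, then $D=E^c$.
\end{lemma}

\begin{proof}
Fix $z$. Take the fields $X_{t,t'}$ of all small quadrilaterals, and push them to $\tF_z$ by the holonomies along all paths. Let $D^0$ be their pointwise span. Since $2\gamma/\kappa>1$, the hypothesis shows that each field is tangent to $D$, so $D^0\subset D$. As $D^0$ is invariant under the transitive group $\Gamma_z$, it has constant rank and is a $C^2$ subbundle. By Lemma \ref{sewing} its generating fields preserve it, so it is tangent to a $C^2$ foliation.

In a foliation chart, \eqref{sew} shows that the transverse coordinate of $\Theta_t(y)$ has increments $O(|t-t'|^{2\gamma/\kappa})$, so it is constant. Hence every leaf is preserved by the group $\Gamma^0\subset\Gamma_z$ generated by the conjugates of holonomies around small quadrilaterals.

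Inside a small product neighbourhood, consecutive stable and unstable arcs can be interchanged at the cost of one small quadrilateral. So a closed path in such a neighbourhood has trivial holonomy modulo $\Gamma^0$. Subdividing homotopies, we see that $\Gamma_z/\Gamma^0$ is a quotient of $\pi_1(N)$ and is countable. By transitivity, countably many leaves cover $\tF_z$. Therefore $D^0$ has full rank.
\end{proof}

\subsection{The infinitesimal transitivity space}

An element $w=\sum\xi_j\otimes\mathsf e_j$ of $(E^c_p)^*\otimes\mathcal E_p$ gives a real function $\psi_w=\sum\xi_j\cdot\mathcal T_p\mathsf e_j$ on $W^u(p)$. We keep the name $A_t$ for the induced cocycle, so that $\psi_{A_tw}\circ f_t=\psi_w$. Let $K_p$ be the space of $w$ for which $\psi_w$ is constant, and put $|w|_p=\operatorname{dist}(w,K_p)$. Since $A_tK_p=K_{f_tp}$, we have everywhere
\begin{equation}\label{slope}
|w|_p\le Ce^{(\kappa+3\eps)n}|A_tw|_{f_tp}.
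\end{equation}
Also, the H\"older seminorm of $\psi_w$ on $W^u_r(p)$ is at most $C|w|_p$. The following is our non-integrability estimate.

\begin{proposition}\label{nli}
Let $0<r_0\le r$. Every point of $M_*$ has a neighbourhood on which, for some $C$,
\begin{itemize}
\item[(i)] $|w|_p\le C\osc_{W^u_{r_0}(p)}\psi_w$ for all $w$;
\item[(ii)] $|\xi|\le C\sup_{s\in W^s_{r_0}(\pi p)}|\xi\otimes\mathsf e(p,s)|_p$ for all $\xi\in(E^c_p)^*$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $K_p(R)$ be the space of $w$ for which $\psi_w$ is constant on $W^u_R(p)$. Its dimension is upper semicontinuous in $p$, and it equals $K_p$ once $R$ is large, depending on $p$. So the set $M_0$ on which $\dim K_p$ takes its minimum $d_0$ is open and invariant, and $K_p$ is continuous on it. Moreover, for some $R$ we have $\dim K_p(R)=d_0$ on a nonempty open set.

A point of $M_*$ visits this set at a time $t$ so large that $f_t$ maps $r_0$-balls in unstable leaves over $R$-balls. For $p$ near that point, $A_tK_p(r_0)\subset K_{f_tp}(R)$, and so $K_p(r_0)=K_p$ has dimension $d_0$. The two sides of (i) are then continuous families of seminorms with the same continuous kernel. Hence they are locally uniformly equivalent.

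(ii) Let $D_p\subset E^c_p$ be the annihilator of the space of $\xi$ for which the supremum in (ii) vanishes. This is our \emph{infinitesimal transitivity space}. By equivariance, $Df_tD_p\subset D_{f_tp}$ for $t\ge0$. Let $M_1$ be the subset of $M_0$ on which $\dim D_p$ attains its maximum over $M_0$. It is open and forward invariant, so it contains $M_*$. On $M_1$ the space $D_p$ is continuous, and (ii) holds locally with $|\xi|$ replaced by the norm $|\xi|_D$ of the restriction of $\xi$ to $D_p$. We must show that $D=E^c$ on $M_1$.

Proposition \ref{templates}(b) has two consequences. First, $\Delta$ vanishes when $q=f_tp$. So for all $p$, all $s\in W^s_{r_0}(\pi p)$ and all $q\in W^u_r(f_tp)$,
\begin{equation}\label{inD}
\Delta_{f_tp}(g_ts,\pi q)\in Df_tD_p+O(e^{-2\gamma n}).
\end{equation}
Second, suppose that $p$ and $f_tp$ are both close to a given point of $M_*$. By (i) and \eqref{slope},
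\begin{equation}\label{fillD}
\sup_{s,q}|\xi\cdot\Delta_{f_tp}(g_ts,\pi q)|\ge ce^{-(\kappa+4\eps)n}|\xi|_D-Ce^{-2\gamma n}|\xi|,
\end{equation}
where $s$ ranges over $W^s_{r_0}(\pi p)$ and $q$ over $W^u_{r_0/2}(f_tp)$.

We claim that $dH_{pp'}D_p=D_{p'}$ for nearby $p,p'\in M_*$ on one strong leaf. Let $\xi'$ annihilate $D_{p'}$, and put $\xi=\xi'\circ dH_{pp'}$. Suppose first that $p'\in W^u(p)$, and let $t\to\infty$ with $f_{-t}p\to p$. Consider the quadrilaterals at $p$ which appear in \eqref{fillD} for the segment from $f_{-t}p$ to $p$. After conjugation by $H^u$, the holonomy around each of them is a quotient of the holonomies around two quadrilaterals at $p'$. To these \eqref{inD} applies, with $n-O(1)$ in place of $n$. By Proposition \ref{templates}(c), displacements add up to $O(e^{-2\gamma n})$. So the supremum in \eqref{fillD} is $O(e^{-2\gamma n})$, and letting $n\to\infty$ gives $|\xi|_D=0$.

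If $p'\in W^s(p)$, let $t\to\infty$ with $f_tp\to p$, and compare the quadrilaterals at $f_tp$ and $f_tp'$ in the same way, using $H^s$. Carrying the covectors forward and back costs a factor $Ce^{2\eps n}$. So $|\xi|_D\le Ce^{(\kappa+6\eps-2\gamma)n}\to0$. In both cases $dH_{pp'}D_p\subset D_{p'}$, and the dimensions agree. This proves the claim.

Take the closure of the graph of $D|_{M_*}$ in the Grassmann bundle of $E^c$. By Baire's theorem, pairs of points of $M_*$ are dense among the pairs lying on a common local strong leaf. So the closure is invariant under all holonomies, as well as under the flow. Its fibers over $M_1$ are single points. By accessibility all its fibers are single points, so $D|_{M_1}$ extends to a continuous invariant subbundle over $M$. By continuity, \eqref{inD} holds for the extension. Lemma \ref{AS} now shows that it is $E^c$.
\end{proof}

\begin{lemma}\label{noeigen}
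For every $b\in\R$, the unitary operator $\varphi\mapsto\varphi\circ T$ on $L^2(\Sigma,L^2_0(F))$ has no eigenvectors.
\end{lemma}

\begin{proof}
We begin with Hopf's argument. Let $\varphi$ be an eigenvector, and project it to the functions invariant under the stable holonomies between sequences agreeing on $[i,\infty)$. The norm of the projection is independent of $i$ and tends to the norm of $\varphi$ as $i\to-\infty$. So $\varphi$ is almost everywhere invariant under local stable holonomies, and likewise under local unstable ones. Holonomies act strongly continuously on $L^2(F)$, and $m$ is locally equivalent to a product. By Fubini's theorem, $\varphi$ has a continuous version $\Sigma\to L^2_0(F)$, and for this version the invariances and the eigenvalue equation hold everywhere. By Lemma \ref{loops}, if $\chi x\in N_*$ then every element of $\Gamma_{\chi x}$ multiplies $\varphi(x)$ by a constant.

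Take $(x,y)\in\Omega_*$ which is backward recurrent, as almost every point is. Let $k$ be large, with $T^{-k}(x,y)$ close to $(x,y)$, and let $r_0$ be small. The quadrilaterals in \eqref{fillD} for this orbit segment have corners coded by sequences agreeing with $x$ on $[-k,0]$, so their holonomies fix $\varphi(x)$. Shrink the stable side along a geodesic at time $-k$. Lemma \ref{sewing} applies with $\delta=Ce^{-\gamma n}$, and gives fields $X=\Delta+O(e^{-2\gamma n})$ which annihilate $\varphi(x)$. By \eqref{fillD} with $D=E^c$, these fields span the tangent space at $(y,0)$. So $\varphi(x)$ is constant near this point. By transitivity it is locally constant on the connected manifold $F\times\R$. Having mean zero on $F$, it vanishes.
\end{proof}

\section{\texorpdfstring{Spectral bounds for $\LL_b^n$}{Spectral bounds for the transfer operators}}\label{spectral}

\subsection{A scalar estimate}

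Let $S$ and $U$ be spaces of one-sided sequences, with probability measures for which adding one symbol to a cylinder leaves at least a proportion $p_0$ of its measure. We regard cylinders as words, and the \emph{level} of a cylinder is its number of symbols. Some cylinders of level at most $n$ are marked as \emph{good}. For a continuous $\Phi\colon S\times U\to\R$ and cylinders $I\subset S$ and $J\subset U$, put
\[
O(I,J)=\sup_{s,s'\in I,\ u,u'\in J}|\Phi(s,u)-\Phi(s',u)-\Phi(s,u')+\Phi(s',u')|.
\]
In the following conditions, $I'\subset I$ and $J'\subset J$ are cylinders $j$ levels deeper, and $\epsilon_n=e^{-c_1n}$.
\begin{itemize}
\item[(U1)] If $I$ is good, then $O(I',J)\le C_1e^{-c_1j}O(I,J)+\epsilon_n$.
\item[(U2)] If $J$ is good, then $O(I,J')\le C_2e^{-c_1j}O(I,J)+\epsilon_n$.
\item[(U3)] If $J'$ is good, then $O(I,J)\le C_2e^{C_0j}(O(I,J')+\epsilon_n)$.
\item[(U4)] If $I$ and $J$ are good and of level at most $\eps n$, then $O(I,J)>1$. If $J$ has level at least $(1-\eps)n$, then $O(S,J)\le\epsilon_n$.
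\end{itemize}
Let $S'$ be the set of $s$ lying in at least $\eps n/2$ good cylinders of level at most $\eps n$. Let $U'$ be the set of $u$ lying in at most $\eta n$ cylinders of level at most $n$ which are not good.

\begin{lemma}\label{FUP}
Given $\eps,p_0,c_1>0$ and $C_0,C_1\ge1$, there is $\eta\in(0,\eps)$ with the following property. For every $C_2\ge1$ there are $c,n_0>0$ so that, if $n\ge n_0$ and \textup{(U1)--(U4)} hold, then for all $\phi\in L^2(S)$
\[
\int_{U'}\Big|\int_{S'}e^{i\Phi(s,u)}\phi(s)\,ds\Big|^2du\le e^{-cn}\|\phi\|_{L^2(S)}^2.
\]
\end{lemma}

It will be important that $\eta$ does not depend on $C_2$.

\begin{proof}
We may assume that $\phi$ vanishes off $S'$. Let $\varrho=10^{-3}$, and choose $j_1\ge1$ with $C_1e^{-c_1j_1}\le\varrho$. In $S$ we only use good cylinders of level at most $\eps n$. The maximal ones form generation $1$. The \emph{children} of a cylinder of generation $t$ are its maximal good subcylinders at least $j_1$ levels deeper, and they belong to generation $t+1$.

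Let $K=\lfloor c_2n\rfloor$, where $c_2\le\eps/(2j_1)$ is so small that $(2/\varrho)^K\epsilon_n\to0$. Each $s\in S'$ lies in a chain $I_1(s)\supset\dots\supset I_K(s)$ of cylinders of successive generations. For $I$ of generation $t\le K$, put
\[
O_I(J)=O(I,J)+(2/\varrho)^{K-t}\epsilon_n.
\]
By (U1), $O_{I'}(J)\le\varrho\,O_I(J)$ whenever $I'$ is a child of $I$. We fix
\[
\eta=\min\Big(\frac\eps2,\frac{c_2}{10C_0}\Big),\qquad j_0=1+\log(2C_2),\qquad c_0=\frac{e^{-C_0j_0}}{2C_2}.
\]
Call $J$ \emph{active} for $I$ if it is maximal among the good cylinders with $O_I(J)\le1$, and moreover $O_I(J)\ge c_0$. The active cylinders for a given $I$ are disjoint.

\emph{Majorants.} Pick $s_I\in I$, and let $V_I(u)$ be the average of $e^{i(\Phi(s,u)-\Phi(s_I,u))}\phi(s)$ over $s\in I$. By descending induction on the generation, we construct functions $R_I\ge|V_I|$ so that
\begin{equation}\label{cone}
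R_I(u')\le e^{O_I(J)}R_I(u),\qquad|V_I(u)-V_I(u')|\le4O_I(J)R_I(u)
\end{equation}
for every cylinder $J$ and all $u,u'\in J$. In generation $K$, let $R_I^2$ be the average of $|\phi|^2$ over $I$.

Now let $I$ have children $a$ of relative measures $p_a$. Then
\[
V_I=\sum_ap_ae^{i\Phi_a}V_a,\qquad\Phi_a=\Phi(s_a,\cdot)-\Phi(s_I,\cdot).
\]
Put $\bar R=(\sum p_aR_a^2)^{1/2}$, so that $|V_I|\le\bar R$. The induction hypothesis gives, for $u,u'\in J$,
\begin{equation}\label{cone2}
\bar R(u')\le e^{\varrho O_I(J)}\bar R(u),\qquad|V_I(u)-V_I(u')|\le2O_I(J)\bar R(u).
\end{equation}

We claim that every active $J$ contains a point $u_*$ with $|V_I(u_*)|\le(1-c_3)\bar R(u_*)$, where $c_3=p_0^{j_1}(\varrho c_0)^2/20$. Write $O=O_I(J)\in[c_0,1]$. For large $n$ there are $s,s'\in I$ and $u,u'\in J$ whose mixed difference has size at least $O/2$. Let $I'\ni s$ and $I''\ni s'$ be the cylinders $j_1$ levels below $I$, and put $\chi_a=\Phi_a(u')-\Phi_a(u)$. By (U1),
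\begin{equation}\label{phases}
O/4\le|\chi_a-\chi_{a'}|\le1\qquad\text{for all children }a\subset I'\text{ and }a'\subset I''.
\end{equation}
Suppose that the claim fails at both $u$ and $u'$, and normalize so that $\bar R(u)=1$. Regard $v(u)=e^{i\Phi_a(u)}V_a(u)$ and $R(u)=R_a(u)$ as random variables on $I$, equal to zero outside the children. The mean of $v(u)$ is $V_I(u)$, so
\[
|v(u)-V_I(u)|^2+|v(u')-V_I(u')|^2+\big(R(u)-|v(u)|\big)^2
\]
has mean at most $12c_3$. Hence each of $I'$ and $I''$ contains a point where this sum is less than $(\varrho c_0)^2$. Such a point lies in a child $a$ with $R_a(u)\le2$. For this child, \eqref{cone} gives $|V_I(u')-e^{i\chi_a}V_I(u)|\le10\varrho O$. Comparing the two children, we get $|e^{i\chi_a}-e^{i\chi_{a'}}|\le40\varrho O$. This contradicts \eqref{phases} and proves the claim.

Put $c_4=c_3/10$, and let $J_*\subset J$ be the first cylinder containing $u_*$ with $O_I(J_*)\le c_4$. By (U2) it lies at most $j_2$ levels below $J$, for a constant $j_2$. By \eqref{cone2}, $|V_I|\le(1-c_3/2)\bar R$ on $J_*$. Let $\beta_I$ equal $e^{-c_4/2}$ on the cylinders $J_*$ and $1$ elsewhere, and set $R_I=\beta_I\bar R$. Then $R_I\ge|V_I|$. A cylinder $J$ on which $\beta_I$ is not constant strictly contains some $J_*$, so $O_I(J)>c_4$. Hence \eqref{cone2} implies \eqref{cone}, which completes the construction.

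Unwinding the definitions and using the Cauchy--Schwarz inequality in generation $1$, we find
\begin{equation}\label{unwind}
\Big|\int e^{i\Phi(s,u)}\phi(s)\,ds\Big|^2\le\int|\phi(s)|^2\prod_{t<K}\beta_{I_t(s)}(u)^2\,ds.
\end{equation}

\emph{Counting active cylinders.} Fix $s\in S'$ and write $I_t=I_t(s)$. For $u\in U'$, let $J_0\supset J_1\supset\cdots$ be the good cylinders containing $u$. By (U4), for each $t<K$ there is a first $k=k(t)$ with $O_{I_t}(J_k)\le1$, and $k(t)\ge1$. If $J_k$ lies $j$ levels below $J_{k-1}$, then (U3) gives
\[
O_{I_t}(J_k)\ge e^{-C_0j}/(2C_2).
\]
Since $O_{I_t}$ decreases by a factor $\varrho$ at each generation, at most $j_0+C_0j$ values of $t$ have $k(t)=k$.

If $j>j_0$, this number is at most $4C_0(j-1)$. The numbers $j-1$ add up to at most $\eta n$, so these long gaps account for at most $4C_0\eta n\le0.4c_2n$ values of $t$. For every other $t$, the cylinder $J_{k(t)}$ is active for $I_t$, and each $k$ occurs boundedly often. Thus $u$ lies in at least $c_5n$ different cylinders which are active for some $I_t$, for a constant $c_5>0$.

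\emph{Conclusion.} Read the symbols of a random $u$ one at a time. Whenever we reach a cylinder $J$ which is active for some $I_t$ and no trial is in progress, we choose one such $t$ and begin a trial lasting $j_2$ symbols. The trial succeeds if $u\in J_*$. Given the preceding symbols, this has probability at least $p_0^{j_2}$. Different trials use different values of $t$, so each success contributes a factor $e^{-c_4}$ to the product in \eqref{unwind}. Every $u\in U'$ undergoes at least $c_5n/(j_2+1)$ trials. Conditioning successively, we get
\[
\int_{U'}\prod_{t<K}\beta_{I_t}(u)^2\,du\le\big(1-p_0^{j_2}(1-e^{-c_4})\big)^{c_5n/(j_2+1)}.
\]
The lemma follows by integrating \eqref{unwind} over $U'$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

We may assume that $\lambda$ is large and $\|\psi\|_\lambda=1$. Choose $n$ so that, with $\ell=hn$,
\[
\lambda\asymp e^{(\kappa+20\eps)\ell},\qquad\text{and put}\qquad\delta=e^{-\gamma\ell},\quad\rho=\delta e^{\eps\ell},\quad n_\lambda=5n.
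\]
Let $\psi'\in L^2(\Sigma^+\times F)$ have norm one, and put $\varphi'=\psi'\circ T^{2n}$. We must show that
\[
\langle\LL_b^{5n}\psi,\psi'\rangle=\int\psi\circ T^{-3n}\cdot\overline{\varphi'}\,d\hat m
\]
is \emph{negligible}, by which we mean $O(e^{-cn})$ uniformly in $b$, $\psi$ and $\psi'$.

\emph{Step 1: reduction to one cylinder.} Let $\hat x$ agree with $x$ on $(-\infty,-n]$ and continue with the reference future of the symbol $x_{-n}$. Define $\varphi(x)$ by transporting $(\psi\circ T^{-3n})(\hat x)$ to $x$ by unstable holonomy. At time $-3n$ this holonomy is $C\delta^2$-close to the identity, by Proposition \ref{templates}(c). Hence
\[
\|\varphi(x)-(\psi\circ T^{-3n})(x)\|\le C(\lambda\delta^2)^\beta,
\]
which is negligible. So we may replace $\psi\circ T^{-3n}$ by $\varphi$. The function $|\varphi|$ is $\mathcal P_{-n}$-measurable, and $|\varphi'|$ is $\mathcal F_{2n}$-measurable. By \eqref{sob},
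\begin{equation}\label{freq}
\|\varphi(x)\|\le1,\qquad\|\varphi(x)\|_\pm\le C\lambda^{\pm1}e^{4\eps\ell}.
\end{equation}

Fix the symbols $x_0,\dots,x_n$, and write the resulting cylinder as $S\times U$, with $s=(x_i)_{i<0}$ and $u=(x_i)_{i>n}$. Its normalized measure has density $1+O(e^{-cn})$ with respect to the product $ds\,du$ of its marginals. So we may use this product instead.

Fix $(s_0,u_0)$, and identify the fiber over $(s,u)$ with the fiber $F\times\R$ over $(s_0,u_0)$ by holonomy through $(s_0,u)$. In these coordinates $\varphi'=\varphi'_u$ does not depend on $s$, while
\[
\varphi=\varphi_s\circ\Theta(s,u)^{-1}.
\]
Here $\varphi_s$ satisfies \eqref{freq}, and $\Theta(s,u)$ is the holonomy around the quadrilateral with opposite corners $(s_0,u_0)$ and $(s,u)$. It is $C\delta$-close to the identity in $C^3$.

Choose a partition of unity $\sum_Q\zeta_Q^2=1$ on $F$ with bounded overlap and $|\nabla\zeta_Q|\le C/\rho$. We take $\zeta_Q$ supported in a ball of radius $\rho$ about a point $y_Q$, inside a chart from a fixed finite volume-preserving atlas.

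\emph{Step 2: good cylinders.} Let $\mathcal O$ be the set of points of $\Omega$ having a neighbourhood on which, for some $r_0$ and $C$, all sequences are $r_0$-interior and the conclusions of Proposition \ref{nli} hold for both $f_t$ and $f_{-t}$. This set is open and contains $\Omega_*$. Let $Y_1$ and $Y_2$ be the compact sets given by Lemma \ref{LD} for the proportions $\eps/6$ and $\eta/3$. Here $\eta$ is the number from Lemma \ref{FUP}. There is no circularity: below, $C_1$ depends only on $Y_1$, and $p_0,c_1,C_0$ depend on neither set.

Fix $Q$. Call a cylinder $I\subset S$ of level $k\le n$ good if some point over $I\times U$, with fiber coordinate in $\operatorname{supp}\zeta_Q$, is mapped into $Y_1$ by $T^{-k}$. Call $J\subset U$ of level $l\le n$ good if some such point over $S\times J$ is mapped into $Y_2$ by $T^{n+l}$. This defines sets $S'_Q$ and $U'_Q$.

In the expression $\varphi\overline{\varphi'}=\sum_Q\zeta_Q^2\varphi\overline{\varphi'}$, discard the terms with $s\notin S'_Q$ or $u\notin U'_Q$. Wherever a discarded term is nonzero, the orbit segment from time $-n$ to time $2n$ has at least $\eps n/2$ points outside $Y_1$, or at least $\eta n$ points outside $Y_2$. By Lemma \ref{LD}, the total discarded over all cylinders $S\times U$ is negligible.

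\emph{Step 3: wave packets.} Let $\Delta_Q(s,u)\in\R^{\dim F}\times\R$ be the displacement of $(y_Q,0)$ under $\Theta(s,u)$, computed in the chart. Near $\operatorname{supp}\zeta_Q$, the map $\Theta(s,u)$ differs from translation by $\Delta_Q$ by $O(\rho\delta)$ in the $F$ coordinate, and not at all in the time coordinate. Therefore
\[
\sum_Q\big\|\zeta_Q\cdot(\varphi_s\circ\Theta^{-1})-(\zeta_Q\varphi_s)(\cdot-\Delta_Q)\big\|^2\le C\big(\delta/\rho+\rho\delta\|\varphi_s\|_+\big)^2.
\]
This is negligible, since $\rho\delta\lambda e^{4\eps\ell}\asymp e^{(\kappa+49\eps-2)\ell}$. By Plancherel's theorem we are left with
\begin{equation}\label{packets}
\sum_Q\int\!\!\int_{U'_Q}\int_{S'_Q}e^{-i\xi\cdot\Delta_Q(s,u)}\,\widehat{\zeta_Q\varphi_s}(\xi')\,\overline{\widehat{\zeta_Q\varphi'_u}(\xi')}\,ds\,du\,d\xi',\qquad\xi=(\xi',b).
\end{equation}

Put $\lambda_\pm=\lambda e^{\pm5\eps\ell}$, and note that $\rho^{-1}\le\lambda_-$. The integral of $\sum_Q|\widehat{\zeta_Q\varphi_s}|^2$ over $|\xi|>\lambda_+$ is at most $C\lambda_+^{-2}(\|\varphi_s\|_+^2+\rho^{-2})$. By duality, its integral over $|\xi|<\lambda_-$ is at most $C\lambda_-^2\|\varphi_s\|_-^2$. Both are negligible by \eqref{freq}. So we may restrict \eqref{packets} to
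\begin{equation}\label{window}
ce^{(\kappa+15\eps)\ell}\le|\xi|\le Ce^{(\kappa+25\eps)\ell}.
\end{equation}
It remains to check that $\Phi=-\xi\cdot\Delta_Q$ satisfies (U1)--(U4) with uniform constants. Lemma \ref{FUP} and the Cauchy--Schwarz inequality in $\xi'$, in $Q$ and in the cylinder $S\times U$ will then complete the proof.

\emph{Step 4: the hypotheses of Lemma \ref{FUP}.} Let $I$ and $J$ have levels $k$ and $l$, and let $(s_1,u_1)\in I\times J$. Follow the orbit of the point over $(s_1,u_1)$ with coordinate $y_Q$. Let $p_i\in M$ be its position at time $i$, and let $\xi_i$ be the covector $-\xi$ transported to $p_i$.

In our coordinates, the holonomy around the quadrilateral with opposite corners $(s_1,u_1)$ and $(s,u)\in I\times J$ is
\[
\Theta(s_1,u_1)\Theta(s_1,u)^{-1}\Theta(s,u)\Theta(s,u_1)^{-1}.
\]
Its displacement is the mixed difference of $\Delta_Q$, up to $O(\delta^2)$. For $|i|\le2n$, the product of $|\xi_i|/|\xi|$ and the second fiber derivative of $T^i$ is $O(e^{7\eps\ell})$. So for $i\in[-k,n+l]\cap[-n,2n]$,
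\begin{equation}\label{mixed}
\Phi(s,u)-\Phi(s_1,u)-\Phi(s,u_1)+\Phi(s_1,u_1)=\xi_i\cdot\Delta_{p_i}(s,u)+O(|\xi|e^{7\eps\ell}\delta^2).
\end{equation}
On the right, $s$ and $u$ stand for the corresponding corners at time $i$. By \eqref{window} the error is $O(e^{(\kappa+56\eps-2)\ell})=O(e^{-2\eps\ell})$. If $l\le n$, Proposition \ref{templates}(b) therefore shows that for each $s\in I$ there is a tensor $w$ at $p_{n+l}$ with
\begin{equation}\label{istemplate}
\Phi(s,\cdot)-\Phi(s_1,\cdot)=\psi_w+\text{const}+O(e^{-2\eps\ell})\quad\text{on }J,
\end{equation}
where we view $J$ inside $W^u_r(p_{n+l})$.

If $J$ is good, take for $u_1$ the future of a point witnessing this. For any $s_1$, our orbit is then $o(1)$-close to $Y_2$ at time $n+l$. Indeed, the two sequences agree on $[0,\infty)$, and the fiber coordinates at that time differ by $O(\rho e^{3\eps\ell})$. In the same way, if $I$ is good and $s_1$ is the past of a witness, then for any $u_1$ the orbit is $o(1)$-close to $Y_1$ at time $-k$. Near these compact sets, the properties defining $\mathcal O$ hold with uniform constants. In particular, for good $J$, Proposition \ref{nli}(i) and \eqref{istemplate} give
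\begin{equation}\label{wbound}
|w|_{p_{n+l}}\le C(Y_2)\big(O(I,J)+e^{-2\eps\ell}\big).
\end{equation}

A cylinder $j$ levels below $J$ has diameter $O(e^{-hj})$ in $W^u_r(p_{n+l})$. So \eqref{wbound} and the H\"older bound for $\psi_w$ give (U2), for a fixed small $c_1\le\eps h$ and all large $n$. The same argument for the reversed flow gives (U1), with $C_1$ depending only on $Y_1$.

For (U3), choose $u_1$ from a witness for $J'$, and let $w$ represent the function in \eqref{istemplate} on $J$. On $J'$ that function is represented by $A_tw$, where $t$ is the duration of the $j$ additional steps. Now apply \eqref{wbound} to $A_tw$ and $J'$, and then \eqref{slope}. The exponent $C_0$ comes from \eqref{slope} alone.

For the first part of (U4), take $s_1$ and $u_1$ from witnesses for $I$ and $J$. Since $k\le\eps n$, we have $|\xi_{-k}|\ge ce^{-\eps\ell}|\xi|$. By Proposition \ref{nli}(ii), there is $s\in I$ for which $\xi_{-k}\otimes\mathsf e(p_{-k},s)$ has seminorm at least $ce^{-\eps\ell}|\xi|$. The image of this tensor at $p_{n+l}$ is a valid choice of $w$ in \eqref{istemplate}. The orbit segment has length at most $(1+4\eps)\ell$, so \eqref{slope} and \eqref{window} give
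\[
|w|_{p_{n+l}}\ge ce^{-(\kappa+12\eps)\ell}|\xi|\ge ce^{3\eps\ell}.
\]
By \eqref{wbound}, $O(I,J)>1$ for large $n$.

Finally, if $l\ge(1-\eps)n$, the quadrilaterals in $S\times J$ have depth at least $(2-\eps)\ell$. By \eqref{mixed} with $i=0$ and Proposition \ref{templates}(c),
\[
O(S,J)\le C|\xi|e^{-\gamma(2-\eps)\ell}+Ce^{-2\eps\ell}\le\epsilon_n
\]
for large $n$. This verifies (U4). Proposition \ref{key} follows, and with it Theorems \ref{A} and \ref{B}.\qed

\begin{thebibliography}{PSW}
\bibitem[Bo]{Bo} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).
\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem[BW]{BW} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).
\bibitem[CaL]{CaL} R. Castorrini and C. Liverani, \emph{Quantitative statistical properties of two-dimensional partially hyperbolic systems}, Adv. Math. 409 (2022).
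\bibitem[CL]{CL} M. Ceki\'c and T. Lefeuvre, \emph{Semiclassical analysis on principal bundles}, arXiv:2405.14846.
\bibitem[DD]{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.
\bibitem[D1]{D1} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. 147 (1998).
\bibitem[D2]{D2} D. Dolgopyat, \emph{On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. 130 (2002).
\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE 11 (2018).
\bibitem[FP]{FP} D. Feyel and A. de La Pradelle, \emph{Curvilinear integrals along enriched paths}, Electron. J. Probab. 11 (2006).
\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem[PZ]{PZ} M. Pollicott and D. Zhang, \emph{Rapid mixing for compact group extensions of hyperbolic flows}, arXiv:2405.07356.
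\bibitem[PSW]{PSW} C. Pugh, M. Shub and A. Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86 (1997).
\bibitem[Si]{Si} S. Siddiqi, \emph{Decay of correlations for certain isometric extensions of Anosov flows}, arXiv:1908.08550.
\bibitem[Ts]{Ts} M. Tsujii, \emph{Exponential mixing for generic volume-preserving Anosov flows in dimension three}, J. Math. Soc. Japan 70 (2018).
\bibitem[TZ1]{TZ1} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem[TZ2]{TZ2} M. Tsujii and Z. Zhang, \emph{Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow}, arXiv:2604.18891.
\bibitem[Wu]{Wu} W. Wu, \emph{Exponential mixing of frame flows in negative curvature}, arXiv:2612.32366.
\end{thebibliography}

\end{document}
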